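\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsfonts,amsthm,amsmath,amssymb,latexsym}

\def\D{{\bf D}}
\def\Sol{\mathcal{H}}
\DeclareMathOperator{\area}{area}
\newcommand{\head}[1]{\par\vskip .25cm\noindent{\bf #1}\ \ }
\begin{document}

\title{A measured Ehrenpreis theorem for Galois covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any two hyperbolic surfaces of finite area, both closed or both punctured, have finite unbranched Galois covers which are almost isometric outside a set of arbitrarily small relative area. A single cofinal tower of normal subgroups of $PSL_2(\mathbb Z)$ serves for all punctured surfaces, and a single tower of Hurwitz surfaces serves for all closed ones. The main step is to prove that a random, almost isometric partial correspondence between two surfaces defines an acylindrical HNN extension.
\end{abstract}

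\maketitle

\section{Introduction}

This paper concerns the problem that motivates the study of the baseleaf preserving mapping class group $Mod(\Sol)$ of the punctured solenoid $\Sol$ by Penner and \v Sari\'c \cite{PS} and by Bonnot, Penner and \v Sari\'c \cite{BPS}. The Ehrenpreis conjecture asks for finite covers of two given surfaces which are nearly conformally equivalent. As Sullivan observed, this amounts to density of the $Mod(\Sol)$-orbits in the Teichm\"uller space of $\Sol$. Our main result is that, if closeness is required only outside a set of small relative area, then both covers can be taken to be Galois, and they can be taken from one tower which does not depend on the surfaces.

Kahn and Markovi\'c proved the conjecture for closed surfaces \cite{KM2}, and proved its analogue in the normalized Weil--Petersson metric for punctured surfaces \cite{KM1}. Luo \cite{Luo} bounded the degrees in the closed case, and Bowen \cite{Bo1} had earlier obtained covers of infinite degree. These covers are assembled from pairs of pants or triangles, with no control on their symmetry. One of the two covers can always be replaced by its Galois closure. Doing so on the two sides alternately need not terminate, as a Hecke correspondence already shows. Galois covers are also scarce: a surface has at most $n^{O(\log n)}$ of them in degree $n$ \cite{Lub}, among superexponentially many covers. We know of no earlier result of Ehrenpreis type in which both covers are Galois.

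An {\it $\epsilon$-almost isometry} is an orientation preserving quasiconformal diffeomorphism $h:X_1\to X_2$ with the following property. For all $x$ outside a set of area at most $\epsilon\area(X_1)$, the disk of radius $1/\epsilon$ about $x$ is embedded and $h$ is locally $(1+\epsilon)$-bi-Lipschitz on it. Since $h$ is a single bijection, this is a global condition, much stronger than having large injectivity radius.

Fix a lattice $\Delta<PSL_2(\mathbb R)$. A {\it TLC structure} $\rho$ is a marked hyperbolic structure on a torsion free finite-index subgroup of $\Delta$. It gives a surface $X_\rho(N)$ for every finite-index subgroup $N$ of its domain (see Section 2).

\head{Theorem 5.2} {\it There is a cofinal decreasing sequence of finite-index normal subgroups $N_k$ of $\Delta$ with the following property. For any two TLC structures $\rho,\rho'$ and any $\epsilon>0$, there is an $\epsilon$-almost isometry $X_\rho(N_k)\to X_{\rho'}(N_k)$ for all large $k$.}
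\vskip .2cm

For $\Delta=PSL_2(\mathbb Z)$, these maps represent elements of $Mod(\Sol)$ which are mapping class like in the sense of \cite{BPS}. They all normalize the same normal subgroup $N_k$.

\head{Corollary 5.3} {\it Let $Y,Y'$ be hyperbolic surfaces of finite area, both closed or both punctured. For every $\epsilon>0$ there are finite unbranched Galois covers $X\to Y$, $X'\to Y'$ and an $\epsilon$-almost isometry $X\to X'$. Moreover, there is one tower of Hurwitz surfaces $H_k$ such that every closed $Y$ has, for all large $k$, a Galois cover with an $\epsilon_k$-almost isometry onto $H_k$, where $\epsilon_k\to0$. The same holds for punctured $Y$ with one tower of Galois covers of the modular orbifold.}
\vskip .2cm

We do not remove the exceptional set, so our theorem does not contain those of \cite{KM1,KM2}. As we explain at the end of Section 5, removing it would give closed surfaces whose quasiconformal homogeneity constants tend to $1$.

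The proof starts from a random graph $W$ on about $n$ vertices. It is the spine of a surface which lies almost isometrically over both given surfaces, and a small fixed proportion of its edges is left out on purpose. The two projections embed the fundamental group of each component of $W$ into $\Delta$ in two ways. They therefore define a multiple HNN extension $\mathcal G(W)$ of $\Delta$.

\head{Theorem 4.3} {\it There is an integer $k$ such that, with probability tending to $1$ as $n\to\infty$, no non-trivial element of $\mathcal G(W)$ fixes pointwise a segment of length $2k+1$ in the Bass--Serre tree.}
\vskip .2cm

The count behind this theorem is essentially critical when all edges are present, and the omitted edges make it subcritical. Wise's hierarchy theorem \cite{Wi} then provides finite quotients of $\mathcal G(W)$, and their restrictions to $\Delta$ are the deck groups we need.

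The graph $W$ is a randomized form of Bowen's construction of free subgroups in lattices \cite{Bo2}. The first moment method is used in the spirit of Gromov's randomly labelled graphs \cite{Gr}, and the encoding in Section 4 follows an idea of Ziv and Lempel \cite{ZL}.

\section{Preliminaries}

Let $\D$ be the hyperbolic unit disk with origin $o$, and let $G=PSL_2(\mathbb R)$ be its group of orientation preserving isometries. All surfaces are oriented. We fix a lattice $\Delta<G$, possibly with torsion, and a word metric on it. The group $\Delta$ is word hyperbolic, and centralizers of its non-trivial elements are cyclic. Its finitely generated subgroups are quasiconvex, and they are separable \cite{Sc}.

\head{Definition 2.1} A {\it TLC structure} is a homomorphism $\rho:\Gamma\to G$ given by conjugation by a quasiconformal homeomorphism of $\D$, where $\Gamma<\Delta$ is torsion free and of finite index. For $N<\Gamma$ of finite index we put $X_\rho(N)=\D/\rho(N)$.
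\vskip .2cm

The topological type and the area of $X_\rho(N)$ depend only on $N$. For $\Delta=PSL_2(\mathbb Z)$, these structures represent the transversely locally constant points of the Teichm\"uller space of $\Sol$ \cite{PS}.

\head{Definition 2.2} A point $x$ of a possibly incomplete hyperbolic surface $R$ is {\it $r$-deep} if the closed geodesic segment of length $r$ from $x$ exists in $R$ in every direction.
\vskip .2cm

Depth is preserved by locally isometric covering maps. Paths of length at most $r$ from an $r$-deep point stay in a compact subset of $R$.

The following combination of known results is our source of finite quotients.

\head{Theorem 2.3} \cite{BF,Ka,Wi,HW} {\it Let $A_1,\dots,A_s$ be finitely generated free groups, each with two injective homomorphisms $\lambda_1,\lambda_2:A_j\to\Delta$, and let
$$\mathcal G=\langle \Delta,t_1,\dots,t_s\mid t_j\lambda_1(g)t_j^{-1}=\lambda_2(g),\ g\in A_j\rangle .$$
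Suppose that all segments of some fixed length in the Bass--Serre tree have trivial pointwise stabilizer. Then every finite-index subgroup $N_0<\Delta$ contains a finite-index normal subgroup $N$ of $\Delta$ such that $\lambda_1^{-1}(N)=\lambda_2^{-1}(N)$ in each $A_j$.}
\vskip .2cm

Indeed, a finite acylindrical graph of hyperbolic groups with quasiconvex edge groups has hyperbolic fundamental group \cite{BF}, and its vertex groups are quasiconvex \cite{Ka}. This applies to $\mathcal G$ and to the groups obtained by omitting some of the $t_j$. Hence $\mathcal G$ is a hyperbolic group with a quasiconvex virtual hierarchy. Such a group is virtually compact special (\cite[Theorem 13.3]{Wi}, see also \cite[Theorem 10.2]{Ag}), so its quasiconvex subgroups are separable \cite{HW}. Choose a finite quotient of $\mathcal G$ which separates $N_0$ from representatives of its other cosets in $\Delta$. The intersection $N$ of its kernel with $\Delta$ is as required.

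We also need two elementary facts about surfaces.

\head{Lemma 2.4} {\it Let $r,\delta>0$. Every hyperbolic surface of finite area has a finite cover $Y$ containing a domain $\Omega$ with these properties: $\Omega$ is the interior of a compact hyperbolic surface with non-empty geodesic boundary, and its $r$-deep points have area at least $(1-\delta)\area(Y)$.}

\head{Proof} For a closed surface, take a cyclic cover of large degree dual to a non-separating simple closed geodesic, and remove one lift of the geodesic.

For a punctured surface, we may assume that there are $l\geq2$ cusps. Choose a homomorphism from the fundamental group to $\mathbb Z$ which is non-zero on every peripheral loop. The associated cyclic cover $Y$ of large prime degree $p$ again has $l$ cusps. Join the cusps of the base in a chain by $l-1$ disjoint simple arcs, and lift each arc once. The boundary of a regular neighborhood of the lifted arcs and the cusps is a simple closed curve. It is homotopic to a curve of length $O(\log p)$, which follows the arcs and the horocycles of length $1$. Its geodesic representative cuts off an $l$-punctured disk of area $2\pi(l-1)$. Let $\Omega$ be the other side. The points of $Y$ which are not $r$-deep in $\Omega$ have area $O(\log p)$, while $\area(Y)$ is proportional to $p$. $\Box$
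\vskip .2cm

Cutting such an $\Omega$ along disjoint arcs orthogonal to the boundary gives a compact convex polygon $P\subset\D$. Its side pairings $a$ freely generate $F=\pi_1(\Omega)$, which has infinite index in $\pi_1(Y)$. The paired sides $s_a=P\cap aP$ and $a^{-1}s_a$ are pairwise disjoint.

\head{Lemma 2.5} {\it For each $\epsilon\in(0,1)$ there is $\delta\in(0,1)$ with the following property. Let $X_1,X_2$ be homeomorphic hyperbolic surfaces of finite area $\mathcal A$, and let $R_i\subsetneq X_i$ be open and relatively compact. Let $h:R_1\to R_2$ be an orientation preserving, locally $(1+\delta)$-bi-Lipschitz diffeomorphism. Suppose that, for $i=1,2$, the centers of embedded disks of radius $1/\delta$ in $R_i$ have area at least $(1-\delta)\mathcal A$. Then there is an $\epsilon$-almost isometry $X_1\to X_2$.}

\head{Proof} We shrink the $R_i$ until their complements are connected. Put $r=1/\epsilon$, and let $v(s)$ be the area of a hyperbolic disk of radius $s$. We shall choose $s$ large, and then $\delta$ with $1/(2\delta)>\max(s,2r+1)$.

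The minimum of the injectivity radius and the distance to $X_i-R_i$ is a $1$-Lipschitz function on $X_i$. Let $B_i$ be the set where it is at most $1/(2\delta)$, and let $B_i^+$ be the closed $1$-neighborhood of $B_i$. The $2r$-neighborhood of $B_i^+$ has area at most $\delta\mathcal A$. Each component of $B_i^+$ contains an embedded unit disk about a point where the function equals $1/(2\delta)$. So there are at most $\delta\mathcal A$ components.

A maximal $2s$-separated subset $S_i$ of $X_i-B_i$ has at most $\mathcal A/v(s)$ points, and every point of $X_i$ is within $2s$ of $B_i^+\cup S_i$. Adding at most $(\delta+1/v(s))\mathcal A$ arcs of length at most $4s$, we enlarge $B_i^+\cup S_i$ to a closed connected set $T_i$. Its $2r$-neighborhood has area at most
$$\delta\mathcal A+(\delta+1/v(s))(4s+2)\,v(2r+1)\,\mathcal A .$$
We choose $s$ and $\delta$ so that this is less than $\epsilon\mathcal A/5$. Then there is a compact set of area at least $(1-\epsilon)\mathcal A$ consisting of points $x$ with $d(x,T_1)>2r$ and $d(h(x),T_2)>2r$. The closed $r$-disks about these points are embedded and lie in $O=(X_1-T_1)\cap h^{-1}(X_2-T_2)$.

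The set $X_1-O=T_1\cup h^{-1}(T_2)$ is connected. Indeed, a relatively open and closed subset missing $T_1$ is compact, so $h$ takes it to an open and closed subset of $T_2$ lying in $R_2$, which must be empty. Likewise $X_2-h(O)$ is connected.

Choose a compact smooth subsurface $K\subset O$ containing our disks, and add to it the components of $X_1-K$ which miss $X_1-O$. Now $X_1-K$ is connected. So is $X_2-h(K)$, because a component missing $X_2-h(O)$ would pull back to a component of $X_1-K$ missing $X_1-O$. These two complements have the same Euler characteristic and the same numbers of boundary circles and punctures. Thus $h|_K$ extends to a diffeomorphism $X_1\to X_2$, which we may take to be isometric far out in the cusps. $\Box$

\section{The random graph}

By a {\it pair} we mean two TLC structures $\rho_i:\Gamma_i\to G$, with quotient surfaces $Y_i$, together with a domain $\Omega_1\subset Y_1$ as in Lemma 2.4. Let $P_1$ be its polygon, and let $a$ run over the corresponding free basis of $F_1<\Gamma_1$. In formulas in $G$ we write $a$ for $\rho_1(a)$ and $\gamma$ for $\rho_2(\gamma)$. Let $\mu$ be the Haar measure on $G$ which gives $\Gamma_2\backslash G$ mass $1$. Fix small numbers $\delta,\eta>0$.

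Throughout Sections 3 and 4, the only growing parameter is $n$. The word ``bounded'', the constants $C$ and the notation $O(\cdot)$ refer to bounds which are independent of $n$.

\head{Cells.} Let $U$ be a small, relatively compact open neighborhood of $1\in G$. For any choice of elements $u_a\in U$, a partition of unity gives a smooth map $\varphi:P_1\to\D$ which equals $au_aa^{-1}$ near $s_a$ and the identity near $a^{-1}s_a$, for all $a$. These maps tend to the inclusion in the $C^2$ topology as $U$ shrinks. Given $\kappa\in(0,\delta)$, we choose $U$ so that they move points by at most $1/2$, are locally $(1+\kappa)$-bi-Lipschitz, and take geodesics to curves of geodesic curvature at most $\kappa$. The value of $\kappa$ is fixed in Proposition 3.1.

Choose finitely many disjoint, relatively compact Borel sets $c\subset G$ of positive measure, called {\it cells}, whose union injects into $\Gamma_2\backslash G$. We take them so small that $d(xp,x'p)\leq1/2$ for $x,x'\in c$ and $p\in P_1$. A triple $(c,\gamma,c')$ with $\gamma\in\Gamma_2$ is {\it $a$-admissible} if
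$$c^{-1}\gamma c'\subset aU .$$
There are finitely many such triples. For fixed $c$ and $x\in c$, the sets $\gamma c'$ which occur are disjoint subsets of $xaU$. Hence $\sum\mu(c')\leq\mu(U)$, the sum being over $a$-admissible triples starting with $c$. Since $G$ is unimodular, the same bound holds with $c$ and $c'$ exchanged. We also arrange that
\begin{equation}\label{mass}
\sum_{a\text{-admissible}}\mu(c)\mu(c')\geq(1-\eta)\mu(U).
\end{equation}
To do so, take a compact $U'\subset U$ of nearly full measure. If the cells have small diameter in a left invariant metric, then $(c,\gamma,c')$ is admissible as soon as $c^{-1}\gamma c'$ meets $aU'$. If the cells have total measure $1-t$, the sum in (\ref{mass}) is then at least $(1-2t)\mu(U')$.

\head{The graph.} For each cell take a set $V_c$ of $\lfloor n\mu(c)\rfloor$ vertices. For each $a$ and each $a$-admissible triple take
$$\lfloor(1-\eta)\,n\,\mu(c)\mu(c')/\mu(U)\rfloor$$
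directed $a$-edges of type $(c,\gamma,c')$. For each $a$ and $c$, attach the initial ends of the $a$-edges of types $(c,\cdot,\cdot)$ to $V_c$ by a uniformly random injection. Attach the terminal ends of the $a$-edges of types $(\cdot,\cdot,c)$ in the same way. The bounds above show that this is possible for large $n$. All these choices are independent, and we call the resulting graph $W^0$. It has at most $n$ vertices, and at least $(1-2\eta)n$ edges for each $a$.

An $a$-edge $e$ of type $(c,\gamma,c')$ has two {\it labels} in $\Delta$, namely $\lambda_1(e)=a$ and $\lambda_2(e)=\gamma$. Labels are inverted when an edge is reversed and are multiplied along paths. The first labels along a reduced path spell a reduced word. For a path $\alpha$ with $|\alpha|$ edges put
$$\ell_i(\alpha)=d\big(o,\rho_i(\lambda_i(\alpha))o\big).$$

\head{The surface.} Let $W\subset W^0$ be a subgraph containing all the vertices. Take a copy of the interior of $P_1$ for each vertex. For each $a$-edge of $W$ from $v$ to $v'$, glue the open side $s_a$ of the copy at $v$ to the open side $a^{-1}s_a$ of the copy at $v'$. This gives an incomplete hyperbolic surface $\Sigma$ with spine $W$, and a local isometry $\Sigma\to\Omega_1$ which induces $\lambda_1$.

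Choose a point $x_c$ in each cell. Let $v\in V_c$. If an $a$-edge of type $(c,\gamma,c')$ leaves $v$, put $u_a=a^{-1}x_c^{-1}\gamma x_{c'}\in U$, and otherwise put $u_a=1$. Map the copy of $P_1$ at $v$ to $Y_2$ by the projection of $x_c\varphi$. Near a glued side $s_a$ we have $x_c\varphi=\gamma x_{c'}a^{-1}$. So these maps fit together to an orientation preserving, locally $(1+\delta)$-bi-Lipschitz smooth map
$$f:\Sigma\to Y_2$$
which induces $\lambda_2$.

\head{Proposition 3.1} {\it If $\kappa$ is small enough in terms of $P_1$ and $\eta$, then the following hold.

\noindent a) There are constants $C,C_1$ such that every reduced path $\alpha$ in $W^0$ satisfies
\begin{equation}\label{lengths}
|\alpha|/C-C\leq\ell_i(\alpha)\leq C_1|\alpha|,\qquad |\ell_1(\alpha)-\ell_2(\alpha)|\leq\eta|\alpha|/8+C .
\end{equation}

\noindent b) The partial products of $\lambda_i$ along reduced paths are uniform quasi-geodesics in $\Delta$, and their orbits of $o$ under $\rho_i$ are uniform quasi-geodesics in $\D$. In particular, $\lambda_i$ is injective on the fundamental group of each component of $W$.

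\noindent c) If $B\subset Y_2$ is a Borel set with closed $1$-neighborhood $B^+$, then}
$$\area(f^{-1}B)\leq n\area(P_1)\area(B^+)/\area(Y_2).$$

\head{Proof} The upper bound on $\ell_i$ holds because there are finitely many labels. Fix $p$ in the interior of $P_1$. The geodesic from $p$ to $\lambda_1(\alpha)p$ runs through the chain of translates of $P_1$ prescribed by $\alpha$. Its length is within a bounded amount of $\ell_1(\alpha)$. It is at least $|\alpha|/C-C$, since the paired sides are disjoint.

Develop $f$ along this chain, taking $W=W^0$. The geodesic goes to a curve of curvature at most $\kappa$, whose endpoints are at bounded distance from $o$ and $\lambda_2(\alpha)o$. The angle $\theta$ between such a curve and the radial direction from its initial point satisfies $|\theta|'\leq\kappa-\sin|\theta|$, so $\sin|\theta|\leq\kappa$. The distance between the endpoints is therefore at least $\sqrt{1-\kappa^2}$ times the length of the curve. For small $\kappa$ we get $|\ell_1(\alpha)-\ell_2(\alpha)|\leq2\kappa\ell_1(\alpha)+C$. Since $\ell_1(\alpha)\leq|\alpha|\max_a d(o,ao)$, this proves a).

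Part b) follows by applying a) to subpaths, because orbit maps are Lipschitz for the word metric.

For c), fix $p\in P_1$. If the copy of $p$ at $v\in V_c$ maps into $B$, then $xp$ projects into $B^+$ for all $x\in c$. The number of such $v$ is thus at most $n\,\mu\{x\in\Gamma_2\backslash G: xp\in B^+\}=n\area(B^+)/\area(Y_2)$. Now integrate over $p$. $\Box$
\vskip .2cm

From now on we are given finitely many pairs, all with the same $\eta$ and $n$. We let $W^0$ be the disjoint union of their graphs, chosen independently.

A {\it marked graph} $\Theta$ is a finite graph without isolated vertices, with a set of marked vertices which meets every component and contains all vertices of valence other than two. The marked vertices divide $\Theta$ into {\it arcs}, which we orient. We also assign one of the pairs to each component. A {\it label system} prescribes $\lambda_1(\alpha)$ and $\lambda_2(\alpha)$ for each arc $\alpha$, each as a product of $|\alpha|$ edge labels. We write $E$ for the number of edges of $\Theta$ and put
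$$\ell(\Theta)=\sum_\alpha\ell_2(\alpha),\qquad L=\log n .$$

\head{Lemma 3.2} {\it Fix $m$. Let $\Theta$ be a marked graph with at most $m$ arcs and $E\leq mL$. The expected number of embeddings $\Theta\to W^0$ with a given label system is}
$$O\big(n^{\chi(\Theta)}e^{-\eta E-\ell(\Theta)}\big).$$

\head{Proof} The first labels of the arcs determine the generator and the direction of every edge. Prescribe also a cell $c_v$ for each vertex and an admissible type for each edge. There are at most $n\mu(c_v)$ choices for the image of $v$, and at most $(1-\eta)n\mu(c)\mu(c')/\mu(U)$ for the image of an edge of type $(c,\gamma,c')$. The chosen edges are attached to the chosen vertices with probability at most the product over the edges of $(|V_c|-E)^{-1}(|V_{c'}|-E)^{-1}$. Since $E=O(\log n)$, the expectation is at most
\begin{equation}\label{sum}
2\,n^{\chi(\Theta)}(1-\eta)^E\sum\mu(U)^{-E}\prod_v\mu(c_v),
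\end{equation}
where the sum is over prescriptions which give the required second labels.

Fix the cells at the marked vertices, and consider an arc with word $a_1^{\pm1}\cdots a_l^{\pm1}$ and second label $\gamma$. A prescription along it consists of cells $c_0,\dots,c_l$ and labels $\gamma_1,\dots,\gamma_l$ with product $\gamma$. It determines the box $\prod_{j=0}^l\gamma_1\cdots\gamma_jc_j$ in $G^{l+1}$. These boxes are disjoint, and they lie in
$$\{(x_0,\dots,x_l): x_0\in c_0,\ x_l\in\gamma c_l,\ x_{j-1}^{-1}x_j\in(a_jU)^{\pm1}\}.$$
Taking $x_0$ and the increments $x_{j-1}^{-1}x_j$ as coordinates, we get
$$\sum\mu(U)^{-l}\mu(c_0)\cdots\mu(c_l)\leq\sup_{g\in G}\mu\{x\in c_0: xg\in\gamma c_l\}.$$
Given $xo$, the point $xgo$ is uniformly distributed on the circle of radius $t=d(o,go)$ about $xo$. It has to lie in a disk of bounded radius about $\gamma o$. This forces $t\geq d(o,\gamma o)-C$, and it has conditional probability $O(e^{-t})$. The supremum is therefore $O(e^{-d(o,\gamma o)})$.

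Multiply these estimates over the arcs. There are boundedly many marked vertices and the numbers $\mu(c)$ are bounded below, so the sum in (\ref{sum}) is $O(e^{-\ell(\Theta)})$. $\Box$
\vskip .2cm

By Lemma 3.2 for a circle, the expected number of cycles of length $l\leq L$ is at most $C^{l}$. So there is $b>0$ such that, with probability tending to $1$, at most $\sqrt n$ cycles have length less than $bL$. Delete an edge from each of these cycles, and let $W$ denote the result from now on. Thus $W$ has girth at least $bL$. With probability tending to $1$, it has at least $(1-3\eta)n$ edges for each pair and each generator $a$.

\section{No long cylinders}

Let $\mathcal G(W)$ be the group of Theorem 2.3, where the $A_j$ are the fundamental groups of the components of $W$. Lemma 3.2 says, roughly, that the labels of a subgraph $\Theta$ cannot be specified with much less information than $\ell(\Theta)+\eta E$. We shall show that a long segment with non-trivial stabilizer gives a subgraph for which about $\ell(\Theta)$ is enough.

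For each of our structures $\rho:\Gamma\to G$, define $\psi:\Delta\to\D$ by $\psi(\gamma x)=\rho(\gamma)o$. Here $\gamma\in\Gamma$, and $x$ runs over a set of coset representatives containing $1$. The map $\psi$ is Lipschitz and $\Gamma$-equivariant. By comparison of areas, $O(e^R)$ elements of $\Delta$ map into any disk of radius $R$.

Fix a word geodesic from $1$ to each element of $\Delta$. An arc $\alpha$ of a labelled marked graph has two {\it strands}, the geodesics ending at $\lambda_1(\alpha)$ and at $\lambda_2(\alpha)$. We regard all the strands as one map $\sigma:I\to\Delta$, where $I$ is a disjoint union of integer intervals, two for each arc.

The {\it weight} of an interval $[t,t']$ in the $i$-th strand of $\alpha$ is $d(\psi\sigma(t),\psi\sigma(t'))$, where $\psi$ is taken for $\rho_i$. The whole strand has weight $\ell_i(\alpha)$. For subgraphs of $W$, Proposition 3.1(b) and the Morse lemma show that $\psi\sigma$ is a uniform quasi-geodesic on each strand. In this case weights are additive up to a bounded error for each subdivision point.

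Fix a constant $m$. A {\it repetition} on an interval $J\subset I$ consists of an isometric embedding $\tau$ of $J$ in a component of $I$ and an element $\gamma\in\Delta$ such that
$$d(\sigma(t),\gamma\sigma(\tau t))\leq m\quad\text{for all }t\in J .$$
We require that $\gamma\neq1$ if $J$ and $\tau J$ lie in the same strand.

An {\it ordering} of $I$ is a linear order obtained by ordering the strands and choosing a direction on each. A repetition is {\it backward} if $\tau t\leq t$ for all $t\in J$. A {\it description} consists of an ordering and a subdivision of $I$ into at most $m$ intervals, each of which either carries a backward repetition or is declared {\it free}. Its {\it cost} is the total weight of the free intervals.

\head{Lemma 4.1} {\it Let $\Theta$ be a marked graph with at most $m$ arcs and $E\leq mL$. At most $e^{x+O(\sqrt L)}$ label systems on $\Theta$ have a description of cost at most $x$.}

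\head{Proof} The strands have length $O(L)$. So there are $L^{O(1)}$ choices for their lengths, the ordering, the subdivision, the maps $\tau$, and the integer parts of the weights of the free intervals. Fix these choices.

Translate each strand so that it starts at $1$ in its chosen direction. The translation is by an element of the relevant $\Gamma$, so weights are unchanged, and repetitions remain repetitions. We choose the values of $\sigma$ at the subdivision points in order. These values determine the label system.

Let $J=[t_0,t_1]$ be the next interval. Geodesics with the same endpoints stay uniformly close. Hence the choices already made leave boundedly many possibilities for $\sigma(t)$, for each $t\leq t_0$. If $J$ is free of weight $w$, there are $O(e^w)$ choices for $\sigma(t_1)$. It remains to show that there are $e^{O(\sqrt L)}$ choices when $J$ carries a backward repetition.

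Suppose first that all points of $\tau J$ are at most $t_0$. Then $\sigma(t_0)^{-1}\sigma(t_1)$ equals $\sigma(\tau t_0)^{-1}\sigma(\tau t_1)$ up to bounded factors on each side. There are boundedly many choices.

Otherwise $\tau$ is a translation $t\mapsto t-s$ within one strand, with $s\geq0$. The element $\gamma\neq1$ has boundedly many possible values, as one sees at $t=t_0$. Fix it. If $s\geq\sqrt L$, put $j=\lceil(t_1-t_0)/s\rceil=O(\sqrt L)$. Then $t_1-js\leq t_0$ and
$$d(\sigma(t_1),\gamma^j\sigma(t_1-js))\leq jm,$$
which leaves $e^{O(\sqrt L)}$ choices.

If $s<\sqrt L$, then $\sigma(t_1)^{-1}\gamma\sigma(t_1)$ has length at most $s+m$, so it has $e^{O(\sqrt L)}$ possible values. Each value confines $\sigma(t_1)$ to a coset of the cyclic centralizer of $\gamma$. In a hyperbolic group, finite subgroups have bounded order, and elements of infinite order have translation length bounded below. So such a coset has $O(L)$ elements of length $O(L)$. $\Box$
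\vskip .2cm

Call a marked subgraph $\Theta\subset W$ {\it $m$-compressible} if it has at most $m$ arcs, satisfies
\begin{equation}\label{size}
L/m\leq E\leq mL,\qquad \chi(\Theta)L\leq\eta E/4,
\end{equation}
and has a description of cost at most $\ell(\Theta)+\eta E/2$.

\head{Lemma 4.2} {\it For each fixed $m$, the probability that $W$ has an $m$-compressible subgraph tends to $0$.}

\head{Proof} There are $L^{O(1)}$ choices for the abstract marked graph and for the integer part $x$ of $\ell(\Theta)$. For each choice, Lemma 4.1 allows at most $e^{x+\eta E/2+O(\sqrt L)}$ label systems. By Lemma 3.2 and (\ref{size}), each of them occurs in $W^0$ with probability $O(e^{-x-3\eta E/4})$. The total probability is at most $e^{-\eta L/(4m)+O(\sqrt L)}$. $\Box$

\head{Theorem 4.3} {\it There is an integer $k$ such that, with probability tending to $1$ as $n\to\infty$, no non-trivial element of $\mathcal G(W)$ fixes pointwise a segment of length $2k+1$ in the Bass--Serre tree.}

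\head{Proof} Take $k\geq16C_1^2/\eta^2$, with $C_1$ as in (\ref{lengths}). Suppose that $z\neq1$ fixes a segment with edges $e_{-k},\dots,e_k$. For large $n$ we shall find an $m$-compressible subgraph, with $m$ independent of $n$, $W$ and $z$. The theorem then follows from Lemma 4.2.

\head{Axes.} The edge $e_j$ belongs to a component $W_j$ of $W$. Its stabilizer is identified with $\pi_1(W_j)$, so $z$ has an axis in the universal cover $\tilde W_j$.

Identify the stabilizer of a vertex of the tree with $\Delta$. The ends of edges at this vertex correspond to the triples $(W',i,g\lambda_i(\pi_1W'))$, where $W'$ is a component and $i\in\{1,2\}$. Such a triple gives a map $\phi$ from the vertices of $\tilde W'$ to $\Delta$, which sends the endpoint of a based path $\alpha$ to $g\lambda_i(\alpha)$. If two such maps for the same $W'$ and $i$ take the same value at lifts of the same vertex, then their cosets agree.

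At the vertex between $e_j$ and $e_{j+1}$ we obtain maps $\phi_j^+$ on $\tilde W_j$ and $\phi_{j+1}^-$ on $\tilde W_{j+1}$, both equivariant under $z$. They take the two axes to uniform quasi-geodesics invariant under the same element of infinite order. These are at bounded Hausdorff distance from each other. Note that one of $\phi_j^-,\phi_j^+$ uses the first label and the other uses the second.

\head{The subgraphs $\Theta_j$.} Choose a segment $\beta_0$ of the axis in $\tilde W_0$. Working outwards, choose segments $\beta_j$ of the other axes so that the endpoints of $\phi_j^+(\beta_j)$ are at bounded distance from those of $\phi_{j+1}^-(\beta_{j+1})$. Lengths change by a bounded factor at each step. Taking $|\beta_0|$ to be a large fixed multiple of $L$, we have
$$4L/\eta\leq|\beta_j|=O(L)\qquad(|j|\leq k).$$
For $0\leq j\leq k$, let $\Theta_j\subset W$ be the union of the projections of the $\beta_i$ with $|i|\leq j$. Let $E_j$ be its number of edges.

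Cut the $\beta_i$ into boundedly many pieces of length less than $bL/4$. By the girth bound, each piece embeds in $W$, and any two pieces have connected or empty intersection. Mark the endpoints of the pieces and of their pairwise intersections. Every unmarked vertex then has valence two. So each $\Theta_j$ is a marked graph with boundedly many arcs, and each $\beta_i$ is a concatenation of boundedly many arcs.

The projection of $\beta_0$ is embedded or contains a cycle, so $E_j\geq E_0\geq\min(b,4/\eta)L$. A component of $\Theta_j$ which is a tree contains an embedded $\beta_i$, and hence has at least $4L/\eta$ edges. The other components have non-positive Euler characteristic. Thus every $\Theta_j$ satisfies (\ref{size}) with $m$ bounded.

\head{Repetitions.} Let $\alpha$ be an arc traversed by $\beta_j$, where $|j\pm1|\leq k$. Consider its strand for the label used by $\phi_j^\pm$. We claim that this strand divides into boundedly many intervals, each of which has bounded length or carries a repetition into a strand of an arc traversed by $\beta_{j\pm1}$.

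To see this, replace the image of each arc in $\phi_j^\pm(\beta_j)$ and in $\phi_{j\pm1}^\mp(\beta_{j\pm1})$ by the translate of its strand with the same endpoints. Fix a geodesic joining the endpoints of $\phi_j^\pm(\beta_j)$. By the Morse lemma, each translated strand travels synchronously within bounded distance of a subsegment of this geodesic. For each of the two paths, these subsegments cover the geodesic up to gaps of bounded length. An overlap between subsegments from the two paths gives an isometry $\tau$ with $d(g\sigma(t),g'\sigma(\tau t))$ bounded, where $g$ and $g'$ are the translating elements. Put $\gamma=g^{-1}g'$.

If the two strands are the same and $\gamma=1$, then $\phi_j^\pm$ and $\phi_{j\pm1}^\mp$ take the same value at lifts of the initial vertex of $\alpha$. This would give $e_j=e_{j\pm1}$, which is false. The claim follows.

\head{The case of fast growth.} Suppose that $E_k\geq4C_1E_0/\eta$. Order the strands of $\Theta_k$ according to the least $|j|$ for which $\beta_j$ traverses their arc. Declare both strands of each arc of $\Theta_0$ free. For any other arc, the claim covers one strand by backward repetitions, up to intervals of bounded length. Declare these short intervals and the other strand free. By (\ref{lengths}), the cost is at most
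$$\sum_\alpha\max(\ell_1(\alpha),\ell_2(\alpha))+C_1E_0+O(1)\leq\ell(\Theta_k)+\frac{\eta E_k}8+\frac{\eta E_k}4+O(1).$$
So $\Theta_k$ is $m$-compressible for large $n$.

\head{The case of slow growth.} Suppose that $E_k<4C_1E_0/\eta$. Then some $j\in\{1,\dots,k\}$ satisfies
$$E_j-E_{j-1}\leq E_k/k\leq\eta E_j/(4C_1).$$
By the claim, both strands of every arc of $\Theta_{j-1}$ are covered, up to intervals of bounded length, by repetitions into strands of $\Theta_j$.

Take any ordering for $\Theta_j$, together with the opposite ordering. If $\tau$ is a reflection within one strand, split its domain at the center. Every repetition is now backward for at least one of the two orderings. For one of the orderings, the backward repetitions therefore carry at least half of the total weight of the strands of $\Theta_{j-1}$, up to $O(1)$. Use this ordering, and declare everything else free. The cost is at most
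$$\frac12\sum_{\alpha\subset\Theta_j}(\ell_1(\alpha)+\ell_2(\alpha))+C_1(E_j-E_{j-1})+O(1)\leq\ell(\Theta_j)+\frac{\eta E_j}{16}+\frac{\eta E_j}4+O(1).$$
So $\Theta_j$ is $m$-compressible for large $n$. $\Box$

\section{Galois covers}

Theorems 2.3 and 4.3 give a normal subgroup which induces the same cover of $\Sigma$ over both surfaces. We now show that copies of pieces of this cover fill up nearly all of both Galois covers.

\head{Theorem 5.1} {\it Let finitely many TLC structures, a finite-index subgroup $N_0$ contained in all their domains, and $\epsilon\in(0,1)$ be given. Then $N_0$ contains a finite-index normal subgroup $N$ of $\Delta$ such that, for any two of the structures $\rho_1,\rho_2$, there is an $\epsilon$-almost isometry $X_{\rho_1}(N)\to X_{\rho_2}(N)$.}

\head{Proof} Let $\delta_0$ be the constant of Lemma 2.5, and put $\delta=\delta_0/10$ and $r=2/\delta_0$. We are free to restrict the structures to finite-index subgroups.

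\head{Choice of the graph.} For each $(\rho_1,\rho_2)$ we apply Lemma 2.4 twice. First choose $\Omega_2\subset Y_2$ whose $(2r+1)$-deep points have area at least $(1-\delta)\area(Y_2)$. Let $P_2$ be its polygon and $F_2$ its fundamental group, and put $r_1=r+2\operatorname{diam}P_2$. Then choose $\Omega_1\subset Y_1$ whose $r_1$-deep points have area at least $(1-\delta)\area(Y_1)$. This gives finitely many pairs.

Choose $\eta\leq\delta/3$ so small that, for every pair, $3\eta$ times the sum of the areas of the $r_1$-neighborhoods of the sides $s_a$ in $\D$ is at most $\delta\area(P_1)$. Fix $n$ and a graph $W$ which satisfies the conclusion of Theorem 4.3 and has at least $(1-3\eta)n$ edges for each pair and generator.

\head{Completion over $\Omega_1$.} Consider one pair, with its surface $\Sigma$ and map $f$, and put $\mathcal B=n\area(P_1)$. The $a$-edges define a partial permutation of the vertices. Completing these to permutations embeds $\Sigma$ in a possibly disconnected cover $Z_1\to\Omega_1$. Its degree $d_1$ satisfies $(1-\delta)n\leq d_1\leq n$. The complement $Z_1-\Sigma$ consists of at most $3\eta n$ copies of each side $s_a$. Hence the $r_1$-deep points of $\Sigma$ have area at least $(1-3\delta)\mathcal B$.

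Call $x\in\Sigma$ {\it good} if it is $r_1$-deep and $f(x)$ is $2r$-deep in $\Omega_2$. By Proposition 3.1(c), the good points have area at least $(1-4\delta)\mathcal B$.

\head{Completion over $\Omega_2$.} A {\it tile} is a lift of the map $P_2\to Y_2$ through $f$. Different tiles have disjoint interiors, so their number $d_2$ satisfies $d_2\area(P_2)\leq(1+\delta)^2\mathcal B$. Let $\Sigma'\subset\Sigma$ be the union of the interiors of the tiles and of the open paired sides along which tiles meet. Completing partial permutations again, we embed $\Sigma'$ in a cover $Z_2\to\Omega_2$ of degree $d_2$ whose projection extends $f$.

Every good point $x$ is $r$-deep in $\Sigma'$. Indeed, a point $y$ within distance $r$ of $x$ has $f(y)\in\Omega_2$ and is $(2\operatorname{diam}P_2)$-deep in $\Sigma$. Let $p\in P_2$ be any point over $f(y)$. Lifting the geodesics of $P_2$ which start at $p$, we obtain a tile sending $p$ to $y$. So $y\in\Sigma'$.

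\head{Choice of $N$.} We shrink $N_0$ to a finite-index normal subgroup of $\Delta$ such that, for every pair and for $i=1,2$:

\noindent a) $N_0<\Gamma_i$, and $N_0\cap F_i$ acts trivially on the fibers of $Z_i\to\Omega_i$;

\noindent b) $[\Gamma_i:F_iN_0]\geq d_i/\delta$;

\noindent c) the injectivity radius of $X_{\rho_i}(N_0)$ exceeds $r$ at all points over $\Omega_i$.

\noindent This is possible because finitely generated subgroups are separable, $F_i$ has infinite index, and $\Omega_i$ is relatively compact. Let $N<N_0$ be given by Theorem 2.3 for $\mathcal G(W)$. It also satisfies a), b) and c).

\head{Matching the pieces.} Fix a pair. Put $X_i=X_{\rho_i}(N)$, and let $\mathcal A$ be the common area of these surfaces. The preimage of $\Omega_i$ in $X_i$ has $M_i\geq d_i/\delta$ components, all of the same degree $D_i$. By a), each of them covers each component of $Z_i$.

To a component of $Z_i$ of degree $d$ over $\Omega_i$ assign $d\lfloor M_i/d_i\rfloor$ of these components, using none twice. We obtain a covering map of constant degree $q_i=\lfloor M_i/d_i\rfloor D_i$ from an open subset of $X_i$ onto $Z_i$. We have
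$$q_id_i\area(P_i)\geq(1-\delta)M_iD_i\area(\Omega_i)\geq(1-\delta)^2\mathcal A .$$
Hence $q=\min(q_1,q_2)\geq(1-4\delta)\mathcal A/\mathcal B$.

Let $S$ be a component of $\Sigma'$, regarded as a subset of $Z_i$. Its preimage in $X_i$ is a union of copies of the cover of $S$ defined by the kernel of
$$\pi_1(S)\longrightarrow\pi_1(W')\stackrel{\lambda_i}{\longrightarrow}\Delta\longrightarrow\Delta/N ,$$
where $W'$ is the relevant component of $W$. By the choice of $N$, this kernel is the same for $i=1$ and $i=2$. Its index $D$ divides both $q_1$ and $q_2$. Match $q/D$ of the copies in $X_1$ with $q/D$ of the copies in $X_2$, by isomorphisms over $S$.

Doing this for all $S$ gives a diffeomorphism $h:R_1\to R_2$ between relatively compact proper open subsets of $X_1$ and $X_2$. Locally $h$ is a lift of $f$, so it preserves orientation and is locally $(1+\delta)$-bi-Lipschitz. The points of $R_1$ over good points are $r$-deep in $R_1$, and their area is at least
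$$q(1-4\delta)\mathcal B\geq(1-8\delta)\mathcal A .$$
Their images are $r/2$-deep in $R_2$ and have area at least $(1-10\delta)\mathcal A$. By c), the corresponding disks are embedded. Since $r/2=1/\delta_0$ and $10\delta=\delta_0$, Lemma 2.5 completes the proof. $\Box$

\head{Theorem 5.2} {\it There is a cofinal decreasing sequence of finite-index normal subgroups $N_k$ of $\Delta$ with the following property. For any two TLC structures $\rho,\rho'$ and any $\epsilon>0$, there is an $\epsilon$-almost isometry $X_\rho(N_k)\to X_{\rho'}(N_k)$ for all large $k$.}

\head{Proof} Choose a sequence of TLC structures which contains a dense subset of the Teichm\"uller space of every torsion free finite-index subgroup of $\Delta$. Obtain $N_k$ from Theorem 5.1, applied to the first $k$ structures with error $1/(k+1)$. We require $N_k$ to lie in the previous term and in all subgroups of index at most $k$. The sequence is then decreasing and cofinal.

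Let $\rho,\rho'$ and $\epsilon'>0$ be given. Each of the two surfaces defined by $\rho$ and $\rho'$ has a marking preserving $(1+\epsilon')$-bi-Lipschitz diffeomorphism onto the surface of a structure in our sequence. For large $k$ these diffeomorphisms lift to the covers defined by $N_k$. Compose the lifts with the almost isometry given by Theorem 5.1. The result is an $\epsilon$-almost isometry if $\epsilon'$ is small and $k$ is large. $\Box$

\head{Corollary 5.3} {\it Let $Y,Y'$ be hyperbolic surfaces of finite area, both closed or both punctured. For every $\epsilon>0$ there are finite unbranched Galois covers $X\to Y$, $X'\to Y'$ and an $\epsilon$-almost isometry $X\to X'$. Moreover, there is one tower of Hurwitz surfaces $H_k$ such that every closed $Y$ has, for all large $k$, a Galois cover with an $\epsilon_k$-almost isometry onto $H_k$, where $\epsilon_k\to0$. The same holds for punctured $Y$ with one tower of Galois covers of the modular orbifold.}

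\head{Proof} In the punctured case take $\Delta=PSL_2(\mathbb Z)$. Regluing an ideal triangulation of $Y$ with zero shears gives a surface $\D/\Gamma$ with $\Gamma<\Delta$ of finite index. In the closed case let $\Delta$ be the $(2,3,7)$ triangle group. It has a torsion free subgroup of index $84(g-1)$, and hence of genus $g$, for every $g\geq2$ \cite{EEK}.

In both cases $Y=X_\rho(\Gamma)$ for a TLC structure $\rho$, and likewise for $Y'$. For large $k$ the group $N_k$ is contained in $\Gamma$, and it is normal there. Apply Theorem 5.2 to the structures of $Y$ and $Y'$. For the last two statements, let $\rho'$ be the inclusion of $\Gamma$ in $G$, so that the tower is $\D/N_k$. $\Box$
\vskip .2cm

We close with the reason for regarding the exceptional set as a serious matter. Suppose that two incommensurable closed surfaces $\D/\Gamma_1$ and $\D/\Gamma_2$ had Galois covers related by $K_j$-quasiconformal maps $h_j:X_j\to X_j'$ with $K_j\to1$. Along a subsequence, suitable lifts of the $h_j$ converge to an isometry $g$, and $\Gamma_1$ and $g^{-1}\Gamma_2g$ generate a dense subgroup of $G$. Each element of this subgroup is a limit of lifts of self maps of $X_j$, formed from the two deck groups, whose dilatations tend to $1$. Any point of $X_j$ could then be moved to any other by a self map of dilatation $1+o(1)$. Whether such surfaces exist is the gap problem for quasiconformal homogeneity \cite[Question 1 and Problem 2]{BCT}, which to our knowledge is open.

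\head{Question} Do any two closed hyperbolic surfaces have Galois covers which are arbitrarily close in the Teichm\"uller metric, or at least in the normalized Weil--Petersson metric?

\end{document}
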